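# Surfaces in $\mathbb P^3$ and Inoue type surfaces are not weakly rigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a smooth surface in $\mathbb P^3$ of sufficiently divisible degree is diffeomorphic to arbitrarily many surfaces of general type, no two of which are deformation equivalent. The same holds for hypersurface sections of abelian threefolds, and of every threefold whose canonical class is proportional to the polarization. Hence being of Inoue type is not a differentiable invariant, even up to deformation. It also follows that diffeomorphism and deformation equivalence of surfaces differ for every possible fundamental group.

## Introduction

Bauer and Catanese [BC] proved that the homotopy type of an Inoue surface with $p_g=0$ and $K^2=7$ determines a connected component of the moduli space. Their proof led them to the class of *Inoue type manifolds*. These are the quotients $\hat X/G$ of a smooth ample divisor $\hat X$, of dimension at least 2, in a projective $K(\Gamma,1)$ manifold. The finite group $G$ acts on the ambient manifold, acts freely on $\hat X$, and injects into $\mathrm{Out}(\Gamma)$.

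Under further hypotheses, including an indivisibility condition on the class of $\hat X$, they showed that a projective manifold homotopy equivalent to such a quotient is again of Inoue type. They raised the problem of *weak rigidity*: does the topology determine the deformation type, up to complex conjugation? Catanese and Lee then described the smooth limits of hypersurfaces [CL1]. They asked in [CL2] whether hypersurfaces and their limits give all the complex structures on the differentiable manifold underlying an ample divisor in an abelian variety.

For surfaces this is a case of the speculation of Friedman and Morgan [FM] that diffeomorphic algebraic surfaces are deformation equivalent. Counterexamples were found by Manetti [M2], Kharlamov and Kulikov [KK], and Catanese [Ca]. The first simply connected ones are the bidouble covers of Catanese and Wajnryb [CW], and the Horikawa surfaces have recently been added to the list [AK], [AAK]. As far as we know, the question remained open for smooth surfaces in $\mathbb P^3$ and in abelian threefolds.

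We work over $\mathbb C$ and write $\equiv$ for numerical equivalence. Our main result is the following.

**Theorem 0.1.** *For every $r\ge1$ there is a positive integer $d_0$ with the following property. Let $Z\subset\mathbb P^M$ be a normal $\mathbb Q$-Gorenstein threefold with at most isolated singularities and hyperplane class $H$. Assume that $K_Z\equiv\kappa H$ for some $\kappa\in\mathbb Q$. Let $d$ be a sufficiently large multiple of $d_0$, and let $X\in|dH|$ be a smooth surface avoiding $\mathrm{Sing}(Z)$. Then there are smooth projective surfaces $W_1,\dots,W_r$ with ample canonical class such that:*

1. *each $W_j$ is diffeomorphic to $X$ by an orientation preserving map;*
2. *none of $X,W_1,\dots,W_r$ is deformation equivalent to another of them, or to the complex conjugate of another.*

**Corollary 0.2.**

1. *The number of deformation types of complex structures on the 4-manifold underlying a smooth surface of degree $d$ in $\mathbb P^3$ is unbounded as $d$ varies.*
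2. *Every abelian threefold contains smooth ample divisors diffeomorphic to surfaces that are not deformation equivalent to any Inoue type surface.*
3. *The fundamental group of any projective manifold is the fundamental group of arbitrarily many diffeomorphic minimal surfaces of general type, no two of which are deformation equivalent.*

Part (2) answers the question of Catanese and Lee negatively for surfaces. Theorem 0.1 also applies to Inoue type surfaces with $G\neq1$, when the ambient threefold has trivial or ample canonical class and $G$ has isolated fixed points.

The proof combines two independent results. Let $Y$ be a smooth projective surface, $A$ a very ample divisor on it, and $b=(b_1,\dots,b_s)$ a vector of positive integers. We denote by $Y(b)$ a smooth $(\mathbb Z/2)^s$-covering given by equations $z_i^2=f_i$, with $f_i\in H^0(Y,2b_iA)$.

**Theorem 0.3.** *Let $s\ge2$, and let $b,b'\in\mathbb Z^s$ have all entries at least $4$. Assume that $\sum b_i=\sum b_i'$ is odd and that $\sum b_i^2=\sum b_i'^2$. Then there is a positive integer $k_0$, independent of $(Y,A)$, such that $Y(b)$ and $Y(b')$ are orientation preservingly diffeomorphic whenever $k_0$ divides $A^2$.*

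A *canonical surface* is a projective surface with at most rational double points and ample canonical class. For such a surface $S$ put
$$e(S):=2\chi(\mathcal O_S)-\chi(\Omega_S),$$
where $\Omega_S$ is the sheaf of Kähler differentials. This is the Euler number if $S$ is smooth. It is constant in families, because the relative differentials of a family of reduced local complete intersections are flat over the base.

**Definition 0.4.** Let $\lambda\in\mathbb Q$ with $1.35\le\lambda\le2$. A canonical surface $W$ is *of type $\lambda$* if there is a flat double cover $\pi:W\to S$ of a canonical surface, with $\pi_*\mathcal O_W=\mathcal O_S\oplus L^{-1}$, such that
$$L\equiv\lambda K_S,\qquad L\in300\,\mathrm{Pic}(S),\qquad 2e(S)\le1.01\,K_S^2 .$$

**Theorem 0.5.** *The surfaces of type $\lambda$ form a union of connected components of the Gieseker moduli space.*

Manetti [M1] found connected components made of iterated double covers by controlling the degenerations of the base. In Theorem 0.5 the hypotheses are numerical, and nothing needs to be known about the deformations of $S$.

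We do not compute $d_0$. The hypothesis on $K_Z$ serves only to separate the deformation types, and we do not know whether it can be removed.

Section 1 introduces the coverings. Section 2 studies factorizations in the framed mapping class group, and Section 3 deduces Theorem 0.3. Section 4 proves a vanishing theorem, from which Theorem 0.5 follows in Section 5. Section 6 proves the main theorem.

## 1. Coverings with group $(\mathbb Z/2)^s$

In the definition of $Y(b)$ we require the curves $\{f_i=0\}$ to be smooth and their sum to have only nodes. Then $Y(b)$ is a smooth connected surface in the total space of $\bigoplus\mathcal O_Y(b_iA)$. The allowed tuples $(f_i)$ form a connected set, so the deformation type of $Y(b)$ does not depend on them. Omitting pull-backs, we have in K-theory
$$T_{Y(b)}=T_Y+\sum_i\big(\mathcal O(b_iA)-\mathcal O(2b_iA)\big).\tag{1}$$

The following degeneration goes back to Mori [Mo]; see also [CL1].

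**Lemma 1.1.** *Let $Z$ be as in Theorem 0.1, and let $N,n\ge1$. Let $Y\in|NnH|$ be general, and put $A=nH|_Y$ and $d=2^sNn$. Then every smooth $X\in|dH|$ avoiding $\mathrm{Sing}(Z)$ is deformation equivalent to $Y(b^0)$, where*
$$b^0:=N(2^{s-1},\dots,2,1).$$

*Proof.* Choose general $F_i\in H^0(Z,2^iNnH)$ for $0\le i\le s$, with $Y=\{F_0=0\}$. In the total space of $\bigoplus_{i=1}^s\mathcal O_Z(2^{i-1}NnH)$ consider the equations
$$F_0=tz_1,\qquad z_i^2-F_i=tz_{i+1}\quad(1\le i<s),\qquad z_s^2=F_s .$$
This family is finite over $Z\times\mathbb C$. Its fibre at $t=0$ is the smooth complete intersection $Y(b^0)$, so the family is smooth for small $t$. For $t\ne0$, eliminating the $z_i$ identifies the fibre with a member of $|dH|$. The smooth members of $|dH|$ avoiding $\mathrm{Sing}(Z)$ form a connected family. ∎

We now look for other weights with the same two power sums.

**Lemma 1.2.** *Given $r$, there are $s\ge2$, an odd $N\ge5$, and vectors $b^1,\dots,b^r\in\mathbb Z^s$ with entries at least $4$, having the same sum and the same sum of squares as $b^0$, such that the numbers $x_j:=b^j_1/(2^sN)$ satisfy*
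$$0.577<x_1<\dots<x_r<1/\sqrt3 .$$

*Proof.* Put $a=(2^{-1},\dots,2^{-s})$ and fix $\xi\in(0.577,1/\sqrt3)$. For large $s$, the numbers
$$P=1-2^{-s}-\xi,\qquad Q=\tfrac13(1-4^{-s})-\xi^2$$
satisfy $P>0$ and $P^2/(s-1)<Q<P^2$. So there are $s-1$ positive reals with sum $P$ and sum of squares $Q$. This gives a positive vector $y$ with $y_1=\xi$ and with the same two power sums as $a$.

The reflection along $y-a$ sends $a$ to $y$. Approximate the direction of $y-a$ by an integral vector $w$ with $\sum w_i=0$ and exactly two odd entries. Then $(w\cdot w)/2$ is odd, so the reflection along $w$ has a matrix with odd denominators. It preserves both power sums and sends $a$ close to $y$.

Do this for $r$ values of $\xi$, using the same $s$. Multiply the resulting vectors by $2^sN$, where $N$ is a large odd multiple of the denominators of these matrices. ∎

Note that $\sum_i b_i^j=N(2^s-1)$ is odd and that $b_1^j$ is the largest entry of $b^j$.

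## 2. Positive factorizations in the framed mapping class group

Let $G$ be a group generated by a conjugacy class $\mathcal C$, and write $t^g=g^{-1}tg$. Words in $\mathcal C$ are *Hurwitz equivalent* if they are related by moves $t\cdot t'\leftrightarrow t'\cdot t^{t'}$. The next lemma adapts the stabilization arguments of Conway and Parker (see [FV]) and of Auroux [Au].

**Lemma 2.1.** *Assume that $H_2(G,\mathbb Q)=0$. Let $u,v$ be words in $\mathcal C$ with the same length and the same product, and assume that this product is central. Assume also that the letters of each word generate $G$. Then $u^{k_0}$ and $v^{k_0}$ are Hurwitz equivalent for some $k_0\geq1$.*

*Proof.* Let $\mathcal M$ be the monoid of words modulo Hurwitz equivalence, and let $\bar w\in G$ be the product of $w\in\mathcal M$. The group $G$ acts on $\mathcal M$ by conjugation. For $t\in\mathcal C$ we have
$$t\cdot w=w\cdot t^{\bar w},\qquad w\cdot t=t\cdot w^t.\tag{2}$$
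In particular $u$ and $v$ are central in $\mathcal M$.

If $t$ is a letter of $u$, we can write $u=t\cdot w$. Then $\bar w$ commutes with $t$, so $u=w\cdot t=t\cdot w^t=u^t$. Hence $u$ is $G$-invariant, and every element of $\mathcal C$ is a left factor of $u$. The same holds for $v$. Therefore both localizations $\mathcal M[u^{-1}]$ and $\mathcal M[v^{-1}]$ equal the universal group $\hat G$ of $\mathcal M$.

By (2), the kernel $J$ of $\hat G\to G$ is central, and the length identifies $\hat G^{ab}$ with $\mathbb Z$. The exact sequence
$$H_2(G,\mathbb Z)\to J\to\hat G^{ab}$$
shows that $uv^{-1}$ has finite order, say $m$. So for a large multiple $j$ of $m$ we have $u^ju^m=u^jv^m$ and $v^ju^m=v^jv^m$ in $\mathcal M$. It follows that $u^{2j}=u^jv^j=v^{2j}$. ∎

Let $\Sigma$ be a compact oriented surface with non-empty boundary, and let $\phi$ be a framing of $\Sigma$. Let $\mathrm{Mod}(\Sigma)$ be the mapping class group relative to the boundary. Let $\mathrm{Mod}(\Sigma)[\phi]$ be the stabilizer of the class of $\phi$ relative to the boundary. A simple closed curve is *admissible* if it is non-separating and has winding number zero. The Dehn twist about an admissible curve lies in $\mathrm{Mod}(\Sigma)[\phi]$.

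We use the following known results, which all hold in genus at least 10.

* **(F1)** [CS, Theorem B (II)] Let $c_1,\dots,c_\ell$ be admissible curves. Suppose that $c_1,\dots,c_k$ meet pairwise at most once, that their intersection graph is a tree containing $E_6$, and that their regular neighbourhood has genus at least 5. Suppose that each later curve meets the neighbourhood of the preceding ones in a single arc, and that the last neighbourhood is $\Sigma$. Then the twists about the $c_i$ generate $\mathrm{Mod}(\Sigma)[\phi]$.
* **(F2)** The admissible twists form one conjugacy class in $\mathrm{Mod}(\Sigma)[\phi]$. This is a case of the framed change of coordinates principle [CS, §2]; see also [PS, §6.4].
* **(F3)** [RW, §1.1] $H_2(\mathrm{Mod}(\Sigma)[\phi],\mathbb Q)=0$.
* **(F4)** [Kaw] Suppose that two framings have the same boundary winding numbers, and that these are not all odd. Then they are related by an element of $\mathrm{Mod}(\Sigma)$, up to a homotopy which need not be constant on the boundary.

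Fix $b\in\mathbb Z^s$ with $s\ge2$ and all $b_i\ge4$, and put $|b|=\sum b_i$. Let $\mathcal P$ be the affine space of tuples $(p_1,\dots,p_s)$ of monic polynomials of degrees $2b_i$. Let $\mathcal P^\circ$ be the open set where $\prod p_i$ has simple roots. We give the roots of $p_i$ the colour $i$, so that $\pi_1(\mathcal P^\circ)$ is the group of colour preserving braids.

For $p\in\mathcal P^\circ$ and a large disc $\mathbb D\subset\mathbb C$, put
$$\Sigma_b=\{(x,z): x\in\mathbb D,\ z_i^2=p_i(x)\ \text{for all } i\}.$$
This surface has genus $1+2^{s-1}(|b|-2)\ge13$. It has $2^s$ boundary circles, each identified with $\partial\mathbb D$. The form $\omega=dx/(z_1\cdots z_s)$ has no zeros or poles, so it defines a framing $\phi_b$. Every boundary winding number equals $\chi(\Sigma_b)/2^s=1-|b|$.

Next take general forms $f_i(x_0,x_1,x)$ of degrees $2b_i$, monic in $x$. We choose them so that the braid monodromy of the family $y\mapsto(f_i(1,y,\cdot))_i$ is all of $\pi_1(\mathcal P^\circ)$. This is possible for the following reason. A general line in $\mathcal P$ is a special family of this form, and it has full monodromy by Zariski's theorem. Full monodromy persists under a small perturbation of the $f_i$.

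The curves $\{f_i=0\}\subset\mathbb P^2$ lie in the interior of a large disc bundle
$$\mathbb B=\{|x|\le\rho\,|(x_0,x_1)|\}\longrightarrow\mathbb P^1.$$
Let $P_b$ be the covering $z_i^2=f_i$ of $\mathbb B$. Then $P_b\to\mathbb P^1$ is a Lefschetz fibration with fibre $\Sigma_b$. It has $2^{s-1}$ critical points over each vertical tangency of a branch curve, and $2^{s-2}$ over each crossing of two branch curves. After separating the critical values, its monodromy is a word $u_b$ in positive Dehn twists, of length
$$2^{s-1}\sum_i2b_i(2b_i-1)+2^{s-2}\sum_{i<j}4b_ib_j=2^{s-1}\Big(3\sum b_i^2+|b|^2-2|b|\Big).\tag{3}$$
The product of $u_b$ is the lift of the full twist of $\mathbb D$. This is the product of the boundary twists of $\Sigma_b$, which is central.

The next proposition is proved by the method that [PS] and [BS] use for other families of curves.

**Proposition 2.2.** *The letters of $u_b$ are admissible twists, and they generate $\mathrm{Mod}(\Sigma_b)[\phi_b]$.*

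*Proof.* Let $G'$ be the group generated by the letters. We call *arc cycle* a component of the preimage in $\Sigma_b$ of a simple arc which joins two roots and avoids the others.

**Step 1.** *Every arc cycle is admissible, and its twist lies in $G'$.*

An arc cycle is non-separating. Indeed, prolong its arc from one endpoint to a third root of the colour of that endpoint. A suitable component over the new arc meets the given cycle exactly once.

The vanishing cycles are arc cycles. Near a critical point with local model $\zeta\eta=t$, the form $\omega$ is a unit times $d\zeta/\zeta$. So the vanishing cycles have winding number zero, and $G'\subset\mathrm{Mod}(\Sigma_b)[\phi_b]$.

For every pair of colours, equal or not, there is an arc with endpoints of these colours all of whose arc cycles are vanishing cycles. The colour preserving braids act transitively on such arcs. Their lifts lie in $G'$, by the choice of the $f_i$. This proves Step 1.

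**Step 2.** *Some sequence of arc cycles satisfies (F1).*

Join a base point of $\mathbb D$ to all the roots by paths which are otherwise disjoint. The preimage of this star is a graph $\mathcal G$, and $\Sigma_b$ is a regular neighbourhood of it. Its vertex set is $(\mathbb Z/2)^s$. The vertices $v$ and $v+e_i$ are joined by one edge for each root of colour $i$. Two paths of the star form an arc, whose arc cycles are bigons or squares of $\mathcal G$.

Arrange that nine consecutive paths end at $\alpha_7,\dots,\alpha_1,\beta_1,\beta_2$, where the $\alpha_j$ have colour 1 and the $\beta_j$ have colour 2. The eight arcs between consecutive endpoints are isotopic to a chain of segments. Take the following ten curves:

* the square over $\alpha_1\beta_1$ through the vertex $0$;
* the bigon over $\beta_1\beta_2$ with vertices $0,e_2$;
* the two bigons over $\alpha_1\alpha_2$ and $\alpha_2\alpha_3$ with vertices $e_2,e_1+e_2$;
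* the six bigons over $\alpha_1\alpha_2,\dots,\alpha_6\alpha_7$ with vertices $0,e_1$.

Their intersection graph is a tree with three arms, of lengths $1,2,6$. It contains $E_6$. It also has a perfect matching, so the intersection form has rank 10 and the regular neighbourhood has genus 5. Up to isotopy, this neighbourhood is that of the subgraph of $\mathcal G$ traversed by the ten curves.

Now choose one root of each colour, including $\alpha_1$ and $\beta_1$. Their edges form the graph of an $s$-cube, one square of which is already present.

Suppose that the subcube through $0$ in the first $j$ directions is present. Add the edges leaving it in direction $j+1$. These are leaves, so the neighbourhood does not change up to isotopy. Then add the edges of the parallel subcube one at a time. Each completes a square whose other three edges are present.

When the cube is complete, add the remaining edges of $\mathcal G$ one at a time. Each completes a bigon with an edge of the cube.

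At every stage the new arc cycle meets the previous neighbourhood in a single arc. So (F1) applies. ∎

## 3. Diffeomorphism of the coverings

*Proof of Theorem 0.3.*

**Step 1.** *Comparison of the factorizations.*

The surfaces $\Sigma_b$ and $\Sigma_{b'}$ have the same genus and the same number of boundary circles. All their boundary winding numbers equal the even number $1-|b|$. By (F4) there is an orientation preserving diffeomorphism $\psi:\Sigma_{b'}\to\Sigma_b$ which respects the parametrizations of the boundary circles and all winding numbers of closed curves. We identify the two surfaces by $\psi$.

By Proposition 2.2, the letters of each of $u_b$ and $u_{b'}$ generate the group generated by all admissible twists, namely $\mathrm{Mod}(\Sigma_b)[\phi_b]$. The two words have the same central product, and by (3) they have the same length. By (F2), (F3) and Lemma 2.1, there is $k_0$ such that $u_b^k$ and $u_{b'}^k$ are Hurwitz equivalent whenever $k_0\mid k$.

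**Step 2.** *Concentrating the branch locus near a curve.*

Use the same $\mathbb B$ for $b$ and $b'$. Let $U\subset\mathbb P^1$ be a closed disc containing the critical values of both fibrations in its interior. Choose $s_0,s_1,s_2\in H^0(Y,A)$ without common zeros, such that $\Gamma=\{s_2=0\}$ is smooth. The map $g=(s_0:s_1):\Gamma\to\mathbb P^1$ has degree $k=A^2$. After a linear change of $s_0,s_1$, it is unramified over $U$.

For $\tau\in\mathbb C$ consider the following subset of the total space of $A$:
$$T_\tau=\{(y,x):\ s_2(y)=\tau x,\ \ |x|\le\rho\,|(s_0(y),s_1(y))|\}.$$
For small $\tau$ these sets form a smooth family of compact manifolds with boundary. We have $T_0=g^*\mathbb B$, while for $\tau\ne0$ the set $T_\tau$ is a tubular neighbourhood of $\Gamma$ in $Y$. The coverings $z_i^2=f_i(s_0,s_1,x)$ of $T_\tau$ also form a smooth family, because the member $g^*P_b$ at $\tau=0$ is smooth.

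Fix a small $\tau\neq0$, and define $Y(b)$ by the sections $f_i(s_0,s_1,s_2/\tau)$. Over $Y^\circ:=Y\setminus\mathrm{int}\,T_\tau$ this covering is trivial, since it is pulled back from an unramified covering of the ball $\mathbb P^2\setminus\mathrm{int}\,\mathbb B$. By Ehresmann's theorem,
$$Y(b)\cong g^*P_b\ \cup\ (2^s\text{ copies of }Y^\circ).\tag{4}$$
Each boundary component of $g^*P_b$ is attached to a copy of $Y^\circ$ by its projection to $\partial T_0\cong\partial Y^\circ$. The same description, with the same $Y^\circ$, holds for $b'$.

**Step 3.** *Gluing.*

Trivialize $P_b$ and $P_{b'}$ over the disc $\mathbb P^1\setminus\mathrm{int}\,U$, compatibly with one trivialization of the circle bundle $\partial\mathbb B$. Then $\psi$ identifies $g^*P_b$ and $g^*P_{b'}$ outside the $k$ discs $g^{-1}(U)$. This identification commutes with the projections of the boundaries to $\partial T_0$.

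Enclose the $k$ discs in one disc $\tilde U\subset\Gamma$, and trivialize $\partial T_0$ over $\tilde U$. The two fibrations over $\tilde U$ have factorizations $u_b^k$ and $u_{b'}^k$. The change of trivialization does not affect the vanishing cycles, since it introduces only boundary twists.

If $k_0\mid k$, these factorizations are Hurwitz equivalent. So the two Lefschetz fibrations over $\tilde U$ are isomorphic [Kas]. The isomorphism can be taken to be $\psi$ on a reference fibre and $h\times\mathrm{id}$ on the horizontal boundary, where $h$ is a diffeomorphism of $\tilde U$ fixing $\partial\tilde U$. Since $\mathrm{Diff}(\Sigma_b,\partial\Sigma_b)$ has contractible components, we can also make it agree over $\partial\tilde U$ with the identification already chosen.

We obtain an orientation preserving diffeomorphism $g^*P_{b'}\to g^*P_b$. As $h$ is isotopic to the identity relative to $\partial\tilde U$, this diffeomorphism is isotopic to the identity of $\partial T_0$ on each boundary component. Hence it extends over the copies of $Y^\circ$ in (4). ∎

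## 4. A vanishing theorem for canonical surfaces

This section is devoted to the following result.

**Theorem 4.1.** *Let $S$ be a canonical surface with $2e(S)\le1.01\,K_S^2$, such that $K_S\cdot C\ge150$ for every curve $C\subset S$. Let $L$ be a line bundle with $L\equiv\lambda K_S$ and $\lambda\ge1.35$. Then*
$$\mathrm{Ext}^1(\Omega_S,L^{-1})=0 .$$

We follow Reider's method of destabilizing an extension; compare [NR]. We must work with Kähler differentials on the singular surface, in order to control deformations which smooth the double points.

Let $\varepsilon:\tilde S\to S$ be the minimal resolution. We write $K$ both for $K_S$ and for $K_{\tilde S}=\varepsilon^*K_S$. Every Weil divisor on $S$ is $\mathbb Q$-Cartier.

**Lemma 4.2.** *If $\mathcal F$ is torsion free on $S$ and $\mathcal F'=\varepsilon^*\mathcal F/\mathrm{torsion}$, then $\chi(\mathcal F')\ge\chi(\mathcal F)$.*

*Proof.* Locally over $S$, the sheaf $\mathcal F'$ is a quotient of a free sheaf. The singularities are rational, so $R^1\varepsilon_*\mathcal F'=0$. Moreover $\mathcal F\to\varepsilon_*\mathcal F'$ is injective, with cokernel of finite length. ∎

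Let $C\subset S$ be an irreducible curve, with normalization $\nu:C'\to C$. If $\nu^*\mathcal F$ has rank one, we write $\deg_C\mathcal F$ for the degree of $\nu^*\mathcal F/\mathrm{torsion}$. A map between two such sheaves which is generically non-zero along $C$ gives an inequality between their degrees.

**Lemma 4.3.**

* (a) $\deg_C\mathcal O_S(D)\le D\cdot C$ *for every Weil divisor $D$.*
* (b) $\deg_C\mathcal I_C\ge-(2C^2+K\cdot C+2)$.
* (c) $\deg_C\Omega_C\ge-3-\frac12(C^2+K\cdot C)$.

*Proof.* (a) Use the map $\mathcal O_S(D)^{\otimes m}\to\mathcal O_S(mD)$, where $mD$ is Cartier.

(b) Start from the strict transform $\tilde C$. As long as some exceptional curve meets the current divisor positively, add that curve to the divisor. The exceptional curves are $(-2)$-curves, so the self-intersection never decreases. By negative definiteness the process stops. It ends at a divisor $\hat C$ with $\hat C^2\ge\tilde C^2$ and with $-\hat C$ relatively nef.

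By [Li, Theorem 12.1], $\mathcal O(-\hat C)$ is generated by its direct image, which is contained in $\mathcal I_C$. Therefore $\deg_C\mathcal I_C\ge-\hat C\cdot\tilde C$. Negative definiteness also gives $(\hat C+\tilde C)^2\le4C^2$. Using adjunction, we get
$$\hat C\cdot\tilde C\le2C^2-\tilde C^2\le2C^2+K\cdot C+2 .$$

(c) Let $m_\beta$ be the multiplicities of the branches of $C$ at its singular points. Then $\sum(m_\beta-1)\le\mathrm{length}(\nu_*\mathcal O_{C'}/\mathcal O_C)\le p_a(C)$. Hence
$$\deg_C\Omega_C=2g(C')-2-\sum(m_\beta-1)\ge-2-p_a(C).$$
The double dual of $\varepsilon^*\mathcal I_C$ is $\mathcal O(-C_1)$ for a divisor $C_1$ with $\varepsilon_*C_1=C$, so $C_1^2\le C^2$. Lemma 4.2 and Riemann–Roch give $\chi(\mathcal I_C)\le\chi(\mathcal O_S)+\frac12(C^2+K\cdot C)$. This says that $p_a(C)\le1+\frac12(C^2+K\cdot C)$. ∎

On $\tilde S$ we use the slope $\mu(\mathcal F)=c_1(\mathcal F)\cdot K/(K^2\,\mathrm{rk}\,\mathcal F)$, and two standard facts.

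* The bundle $\Omega_{\tilde S}$ is semistable [En]. So its subsheaves have slope at most $1/2$.
* A stable torsion free sheaf, or a stable Higgs bundle, satisfies
$$2\,\mathrm{ch}_2(\mathcal F)\le\frac{c_1(\mathcal F)^2}{\mathrm{rk}\,\mathcal F}\le\mathrm{rk}\,\mathcal F\cdot\mu(\mathcal F)^2K^2.\tag{5}$$

The first inequality in (5) is due to Bogomolov, and to Simpson [Si] for Higgs bundles. It applies to the nef and big class $K$, because stability for $K$ implies stability for nearby ample classes. The second inequality is the Hodge index theorem.

*Proof of Theorem 4.1.* Suppose that
$$0\to L^{-1}\to E\to\Omega_S\to0$$
does not split. The sheaf $\Omega_S$ is torsion free, because $S$ is a normal local complete intersection. So $E$ is torsion free too. Put $E'=\varepsilon^*E/\mathrm{torsion}$. Then $c_1(E')\cdot K=(1-\lambda)K^2$, and Lemma 4.2 with Riemann–Roch gives
$$2\,\mathrm{ch}_2(E')\ge L^2+K^2-2e(S)\ge(\lambda^2-0.01)K^2.\tag{6}$$
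The kernel of the natural map $E'\to\Omega_{\tilde S}$ has rank one and slope $-\lambda$. Hence every subsheaf of $E'$ has slope at most $1/2$.

**Step 1.** *The destabilizing quotient.*

Refine the Harder–Narasimhan filtration of $E'$ to a filtration with stable torsion free factors. Let $\mu_1\ge\mu_2\ge\mu_3$ be their slopes, repeated according to rank. Put
$$\delta:=\lambda+\mu_3=1-\mu_1-\mu_2 .$$
We have $\mu_1\le\frac12$ and $\mu_3\le(1-\lambda)/3$. Therefore
$$0\le\delta\le\tfrac13(1+2\lambda),\qquad\mu_1^2+\mu_2^2\le\tfrac14+(\tfrac12-\delta)^2 .$$
By (5) and (6), $\lambda^2-0.01\le\sum\mu_i^2$, and so
$$(1+2\lambda)\delta-2\delta^2\le0.51 .$$
The left side is concave in $\delta$. It is at least $0.66$ at $\delta=1/5$, and it exceeds $1$ at $\delta=(1+2\lambda)/3$. Hence $\delta<1/5$.

In particular $\mu_2\ge\frac12-\delta>0>\mu_3$. So there is an exact sequence
$$0\to F\to E'\to Q\to0,$$
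where $Q$ is torsion free of rank one and slope $\delta-\lambda$, and $2\mu(F)=1-\delta$. The map $F\to\Omega_{\tilde S}$ is injective, since otherwise $2\mu(F)\le\frac12-\lambda$.

**Step 2.** *We have $\delta<0.11$.*

Consider the Higgs bundle $F^{**}\oplus\mathcal O$ whose Higgs field is the inclusion $F^{**}\to\mathcal O\otimes\Omega_{\tilde S}$. Its slope is $(1-\delta)/3>1/4$. An invariant subsheaf of rank one lies in $\mathcal O$, so its slope is at most $0$. An invariant subsheaf of rank two is an extension of a rank one subsheaf of $\Omega_{\tilde S}$ by a subsheaf of $\mathcal O$, so its slope is at most $1/4$. Hence the Higgs bundle is stable.

Since $\mathrm{ch}_2(F)\le\mathrm{ch}_2(F^{**})$, the inequalities (5) and (6) give $\lambda^2-0.01\le\frac13(1-\delta)^2+(\lambda-\delta)^2$. Equivalently,
$$(2\lambda+\tfrac23)\delta-\tfrac43\delta^2\le\tfrac13+0.01 .$$
The left side increases on $[0,1/5]$ and exceeds $0.35$ at $\delta=0.11$. This proves Step 2.

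**Step 3.** *Restriction to a curve.*

The composite $\varepsilon^*L^{-1}\to E'\to Q^{**}$ is non-zero. Let $D$ be the push-forward to $S$ of its divisor of zeros, so that $K\cdot D=\delta K^2$. We obtain a map
$$E\to\mathcal O_S(D-L)$$
which is surjective in codimension one and restricts to the natural inclusion on $L^{-1}$. We have $D\ne0$, because the extension does not split.

By the Hodge index theorem, $D^2\le\delta\,K\cdot D$. So some component $C$ of $D$ satisfies $D\cdot C\le\delta\,K\cdot C$. Moreover $C^2\le(K\cdot C)^2/K^2\le\delta\,K\cdot C$.

Let $\mathcal N=\nu^*\mathcal O_S(D-L)/\mathrm{torsion}$. By Lemma 4.3 (a),
$$\deg\mathcal N\le-(\lambda-\delta)K\cdot C .$$
The non-zero map $\nu^*E\to\mathcal N$ kills $\nu^*L^{-1}$, since $C$ is a component of $D$. It therefore factors through $\nu^*\Omega_S$. By the conormal sequence $\mathcal I_C\to\Omega_S|_C\to\Omega_C\to0$, one of $\nu^*\mathcal I_C$ and $\nu^*\Omega_C$ maps non-trivially to $\mathcal N$. In either case Lemma 4.3 gives
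$$(\lambda-\delta)K\cdot C\le(1+2\delta)K\cdot C+3 .$$
Since $\lambda-1-3\delta>0.02$, we get $K\cdot C<150$. This is a contradiction. ∎

## 5. Connected components consisting of double covers

**Lemma 5.1.** *Let $\mathcal V\to B$ be a family of canonical surfaces over a smooth pointed curve $(B,0)$. Let $\mathcal M$ be a line bundle on $\mathcal V\setminus V_0$ such that $\mathcal M|_{V_t}\equiv aK_{V_t}$ for all $t\ne0$, with $a\in\mathbb Q$ fixed. Then, after shrinking $B$ and making a finite base change, $\mathcal M$ extends to a line bundle on $\mathcal V$.*

*Proof.* We may assume that there is a simultaneous minimal resolution $\mathcal V'\to\mathcal V$ [Ar]. The pull-back of $\mathcal M$ extends to the smooth space $\mathcal V'$. Its restriction $M_0$ to the central fibre satisfies $(M_0-aK)\cdot K=(M_0-aK)^2=0$. By the Hodge index theorem $M_0\equiv aK$. So the extension has degree zero on all exceptional curves. As $\mathcal V$ has rational singularities, it descends to $\mathcal V$. ∎

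*Proof of Theorem 0.5.*

**Step 1.** *The locus of surfaces of type $\lambda$ is open in the classical topology.*

Let $\pi:W\to S$ be as in Definition 0.4, with involution $\sigma$ and local equation $z^2=f$. There is an exact sequence
$$0\to\pi^*\Omega_S\to\Omega_W\to\Omega_{W/S}\to0 .$$
The last sheaf is generated by $dz$, with the single invariant relation $z\,dz=0$. So $\sigma$ acts trivially on $\mathrm{Ext}^1(\Omega_{W/S},\mathcal O_W)=H^0(\mathcal Ext^1(\Omega_{W/S},\mathcal O_W))$. It follows that the anti-invariant part of $\mathrm{Ext}^1(\Omega_W,\mathcal O_W)$ injects into $\mathrm{Ext}^1(\Omega_S,L^{-1})$.

Every curve $C\subset S$ has $K_S\cdot C=L\cdot C/\lambda\ge300/2$. So the last group vanishes by Theorem 4.1. Thus $\sigma$ acts trivially on the Zariski tangent space of $\mathrm{Def}(W)$. Having finite order, it acts trivially on $\mathrm{Def}(W)$, and so it acts on every fibre $W_t$ of the Kuranishi family.

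The quotients $S_t=W_t/\sigma$ form a flat family, and so do the anti-invariant parts of the sheaves $\mathcal O_{W_t}$. For small $t$, therefore, $S_t$ is a canonical surface and the anti-invariant part is a line bundle $L_t^{-1}$.

The intersection numbers and $e(S_t)$ are constant, and $L_t\equiv\lambda K_{S_t}$ by the Hodge index theorem. The obstruction to dividing $L_t$ by $300$ is its class in $H^2(S_t,\mathbb Z/300)$. This class vanishes on $S$, hence on a neighbourhood of $S$ in the family. So $W_t$ is of type $\lambda$.

**Step 2.** *The locus is closed.*

Let $W_0$ lie in its closure. Choose an irreducible curve in the 5-canonical Hilbert scheme which passes through $W_0$ and meets the locus. Its normalization $B$ carries a family $\mathcal W\to B$. By Step 1, uncountably many fibres are of type $\lambda$.

The family is defined over a countable field, so one of these fibres is isomorphic, as a scheme, to the geometric generic fibre. After a finite base change and shrinking of $B$, we may therefore assume that the data of Definition 0.4 exist in a family over $B\setminus\{0\}$. This includes a line bundle $\mathcal R$ with $\mathcal R^{300}\cong\mathcal L$, where $\mathcal L$ is the family of the bundles $L_t$.

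By uniqueness of the relative canonical model, the involution $\sigma$ extends to $\mathcal W$. Let $\pi:\mathcal W\to\mathcal S=\mathcal W/\sigma$ be the quotient map. The threefold $\mathcal S$ is normal. Its central fibre $S_0=W_0/\sigma$ is reduced and irreducible, and we may assume that it is a principal divisor. Consequently, two reflexive sheaves of rank one on $\mathcal S$ are isomorphic as soon as they are isomorphic outside $S_0$.

On the fibres over $B\setminus\{0\}$, the bundle $\pi^*\mathcal R$ is numerically proportional to the canonical class. By Lemma 5.1, after a base change it extends to $\mathcal W$. The norm of this extension is a line bundle on $\mathcal S$ extending $\mathcal R^2$. So $\mathcal L$ extends to a line bundle on $\mathcal S$. The anti-invariant part of $\pi_*\mathcal O_{\mathcal W}$ is reflexive and agrees with $\mathcal L^{-1}$ outside $S_0$. It is therefore invertible.

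Thus $W_0\to S_0$ is a flat double cover. The surface $S_0$ has quotient singularities, and by flatness it is Gorenstein. So its singularities are rational double points. The class $K_{S_0}+L_0$ is ample, because it pulls back to $K_{W_0}$. Constancy of intersection numbers and the Hodge index theorem give $L_0\equiv\lambda K_{S_0}$. Hence $S_0$ is a canonical surface, with the same $K^2$ and $e$ as the nearby fibres.

Finally, Lemma 5.1 applied to $\mathcal S$ extends $\mathcal R$ itself. So $L_0\in300\,\mathrm{Pic}(S_0)$, and $W_0$ is of type $\lambda$. ∎

## 6. Proof of the main theorem

*Proof of Theorem 0.1.* Take $s$, $N$ and $b^0,\dots,b^r$ as in Lemma 1.2, and put $x_0=1/2$. Let $k_0$ be a common multiple of the integers given by Theorem 0.3 for the pairs $(b^0,b^j)$. Set
$$d_0:=300\,k_0\,2^sN .$$
Write $d=2^sNn$, so that $300k_0$ divides $n$. Take $Y$ and $A=nH|_Y$ as in Lemma 1.1, and put $W_j:=Y(b^j)$ for $0\le j\le r$. By (1), $K_{W_j}\equiv(\kappa+d)H$, which is ample for large $d$.

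**Step 1.** *The surfaces are diffeomorphic.*

By Lemma 1.1, $X$ is deformation equivalent to $W_0$. Since $k_0$ divides $A^2$, Theorem 0.3 shows that each $W_j$ is orientation preservingly diffeomorphic to $W_0$. This proves assertion (1).

**Step 2.** *For $j\ge1$ and large $d$, the surface $W_j$ is of type*
$$\lambda_j:=\frac{x_j}{1-x_j+\kappa/d}.$$

The surface $W_j$ is a flat double cover of $S:=Y(b^j_2,\dots,b^j_s)$, with $L=nb_1^jH=x_jdH$. This class is divisible by $300$. Formula (1) and the equality of the power sums give
$$K_S\equiv\big((1-x_j)d+\kappa\big)H,\qquad K_S^2-2e(S)=\big((3x_j^2-1)d^2+c\big)H_S^2 .$$
Here $c=2\,\mathrm{ch}_2(T_Z)\cdot Y/(H^2\cdot Y)$ does not depend on $d$. As $d\to\infty$,
$$\lambda_j\to\frac{x_j}{1-x_j}\in(1.36,1.37),\qquad\frac{K_S^2-2e(S)}{K_S^2}\to\frac{3x_j^2-1}{(1-x_j)^2}>-0.007 .$$
So the conditions of Definition 0.4 hold for large $d$.

**Step 3.** *For $0\le i<j$, the surface $W_i$ is not of type $\lambda_j$.*

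Otherwise $W_i$ has an involution whose fixed locus is a smooth curve
$$R\equiv\frac{\lambda_j}{1+\lambda_j}K_{W_i}\equiv x_jdH .$$
The $(-1)$-eigenbundle of $T_{W_i}|_R$ is isomorphic to $\mathcal O_R(R)$.

Now $W_i$ lies in the total space of $\bigoplus_m\mathcal O(nb^i_m)$ over $\mathbb P^M$. The tangent bundle of this space is an extension of $T_{\mathbb P^M}$ by $\bigoplus_m\mathcal O(nb^i_m)$, and $T_{\mathbb P^M}$ is a subbundle of a sum of copies of $\mathcal O(2)$. So $\mathcal O_R(R)$ maps non-trivially to $\mathcal O_R(2)$ or to some $\mathcal O_R(nb_m^i)$. Comparing degrees gives $x_jd\le\max(2,x_id)$, which is false.

Being of type $\lambda_j$ is invariant under complex conjugation. By Theorem 0.5 it is also invariant under deformation. Steps 2 and 3 therefore prove assertion (2). ∎

*Proof of Corollary 0.2.* (1) Take $Z=\mathbb P^3$.

(2) Let $Z$ be an abelian threefold and $H$ any very ample divisor. Suppose that $W_1$ is deformation equivalent to an Inoue type surface $X'=\hat X/G$. Then $\pi_1(X')\cong\pi_1(X)\cong\mathbb Z^6$ is abelian, so the injectivity of $G\to\mathrm{Out}(\Gamma)$ forces $G=1$.

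Thus $X'$ is an ample divisor in a projective $K(\mathbb Z^6,1)$ threefold. The Albanese map of this threefold is a homotopy equivalence, hence finite of degree one, hence an isomorphism. So $K_{X'}$ is ample and $T_{X'}$ is a subbundle of a trivial bundle. By Theorem 0.5, $X'$ is of type $\lambda_1$. As in Step 3, the ample bundle $\mathcal O_R(R)$ then embeds in a trivial bundle, which is impossible.

(3) Let $P$ be a projective manifold. A general complete intersection threefold $Z\subset P\times\mathbb P^4$ of high degree has ample canonical class and satisfies $\pi_1(Z)\cong\pi_1(P)$. Apply Theorem 0.1 with $H$ a very ample multiple of $K_Z$. By the Lefschetz theorem, $\pi_1(X)\cong\pi_1(P)$. ∎
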